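\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\win}{\mathrm{win}}
\newcommand{\best}{\mathrm{best}}

\title{From determinacy to intersection spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a $k$-uniform hypergraph whose edges pairwise intersect and whose vertices cannot be two-coloured without creating a monochromatic edge. Erd\H{o}s and Lov\'asz asked in 1975 how many different sizes the intersections of its edges must take. Buci\'c, Glock, and Sudakov proved a lower bound of order $\sqrt{k}/\log k$, whereas there are examples with at most $(k-1)/2$ sizes. This article proves the lower bound $k/(40\ln k)$, even for the intersections with one single edge. So the answer is $k^{1-o(1)}$; whether it is linear remains open. The proof reads the hypergraph as a determined game structure. It shows that in such a structure, if no strategy allows more than $k$ outcomes, the outcomes can be ranked so that lexicographically best strategies often use the top $O(k^5)$ outcomes only. In passing, the article also shows that a Boolean function with a DNF and a CNF of total size $N$ has a decision tree of size $N^{O(\log N)}$, which is optimal.
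\end{abstract}

\section{Introduction}\label{sect:intro}

Extremal set theory asks how large, how small, or how regular a family of sets can be under simple combinatorial constraints. Two of its oldest constraints are that the sets pairwise intersect, and that every colouring of the points with two colours makes some set monochromatic. Each of them is easily met on its own, but together they are very restrictive. The families that meet both are called $3$-chromatic intersecting hypergraphs, and their study goes back to the article of Erd\H{o}s and Lov\'asz~\cite{EL75} that also introduced the local lemma.

One question from~\cite{EL75} concerns the intersection spectrum, \textit{i.e.} the set of the numbers $|E\cap F|$ for distinct edges $E$ and $F$: how large must it be if all edges have $k$ vertices? Erd\H{o}s and Lov\'asz showed that it has at least three elements for large $k$, and they conjectured that its size tends to infinity. They also built examples with odd intersections only, hence with at most $(k-1)/2$ sizes. The bound of three stood for over forty years, until Buci\'c, Glock, and Sudakov~\cite{BGS22} proved the conjecture with $\Omega(\sqrt{k}/\log k)$ sizes, by Ramsey-type and density-increment arguments. This is the best lower bound that I know of, and it leaves a quadratic gap.

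The same objects are studied in game theory under another name. Let two players each pick an edge, and let the outcome be a vertex common to both edges. The absence of a proper two-colouring says that, however the outcomes are split into wins and losses, one player has a winning strategy. In other words, the game structure is determined. Le Roux~\cite{LeRoux14} showed that determinacy alone yields Nash equilibria for many-outcome preferences. (For finite structures this is due to Gurvich~\cite{Gurvich75}, see also~\cite{GN21}.) The key idea in~\cite{LeRoux14} is to lift an order from the outcomes to the sets of outcomes and to pick the best set that one player can enforce. Every better set is then out of this player's reach, so determinacy provides an opposing strategy that meets the chosen set at a prescribed place.

This article applies determinacy to random sets of outcomes, and phrases the argument through the same lift, with an order that is tailored to the structure instead of being given by a player. The result is a concentration theorem: a determined structure may have exponentially many outcomes, but polynomially many of them already carry exponentially many strategies. Linear algebra then yields at least $k/(40\ln k)$ intersection sizes. This answers the question of Erd\H{o}s and Lov\'asz up to a logarithmic factor. It does not prove a linear bound, which is the natural conjecture.

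The other ingredients are classical. The linear algebra is that of Ray-Chaudhuri and Wilson~\cite{RW75} and Frankl and Wilson~\cite{FW81}, in the polynomial form given by Babai~\cite{Babai88}. Discarding rare coordinates by hypercontractivity is the method of~\cite{KKL88} and of Friedgut's junta theorem~\cite{Friedgut98}. It was used for intersecting families by Dinur and Friedgut~\cite{DF09}, and for the first satisfied term of a DNF by Lovett, Wu, and Zhang~\cite{LWZ20}. For sets of size $k$, the junta theorem and the theorem of~\cite{LWZ20} give exponentially many coordinates, which is too many here. The opposing strategy is what brings this number down to a polynomial.

Section~\ref{sect:example} explains the idea on an example; Section~\ref{sect:def} gives the definitions; Section~\ref{sect:main} states the main result and proves it when there are few vertices. Section~\ref{sect:ct} proves the concentration theorem; Section~\ref{sect:app} derives the main result and some further consequences; Section~\ref{sect:lim} shows which assumptions are needed and how far the method may go; and Section~\ref{sect:conc} concludes with a by-product on decision trees.

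\subsection{From simple example to general idea}\label{sect:example}

The following hypergraph is from~\cite{EL75}. Let $S$ be a set of $2k-2$ vertices, and let every $k$-subset of $S$ be an edge. For every partition of $S$ into two halves $A$ and $B$, add a new vertex $z$ and the two edges $A\cup\{z\}$ and $B\cup\{z\}$. Any two edges intersect. Moreover, every two-colouring yields a monochromatic edge: either one colour occurs $k$ times in $S$, or the colours split $S$ into two halves, and then the corresponding vertex $z$ breaks the tie.

This hypergraph has $2k-2+\frac{1}{2}\binom{2k-2}{k-1}$ vertices, each of which decides the winner for some colouring. Linear algebra bounds the number of edges in terms of the number of vertices and the size of the spectrum, so it says next to nothing when the vertices are that many. Yet the tie-breakers are dispensable in the following sense. If the first player is given each vertex with probability $5/6$ instead of $1/2$, he or she will most likely own an edge within $S$. Since a fixed edge is owned with probability $(5/6)^k$ only, the small set $S$ must contain exponentially many edges, and linear algebra becomes effective again.

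In general there is no visible candidate for $S$. So let the first player receive each vertex with probability $1/2$ and pick a best available edge, and let $W$ consist of the vertices that are picked most often. Now forbid a random sixth of the vertices. If no edge survives within $W$, determinacy gives the opponent an edge $G$ made of forbidden vertices and of vertices outside $W$. This one edge must meet all the edges that the first player might still pick, and it must meet them outside $W$. However, a vertex that is rarely picked remains rarely picked once the forbidden vertices are known, and $G$ has only $k$ vertices. So this situation is unlikely.

\subsection{Definitions}\label{sect:def}

All the sets of vertices or outcomes in this article are finite. A strategy matters here only through the outcomes that it leaves possible, so it is identified with the set of these outcomes.

\begin{definition}[Structures, enforcement, determinacy]\label{defn:structure}
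A structure is a triple $\langle O,\cE_1,\cE_2\rangle$ where $O$ is a set (of outcomes), and $\cE_1$ and $\cE_2$ are non-empty families of subsets of $O$ (the strategies of players $1$ and $2$) such that every member of $\cE_1$ meets every member of $\cE_2$.
\begin{itemize}
\item Player $i$ can enforce $P\subseteq O$ if $P$ includes a member of $\cE_i$.
\item The structure is determined if for every $P\subseteq O$, player $1$ can enforce $P$ or player $2$ can enforce $O\setminus P$.
\item The width of the structure is the largest size of a member of $\cE_1\cup\cE_2$.
\end{itemize}
\end{definition}

Note that strategies are non-empty, and that the two alternatives in the definition of determinacy exclude each other.

\begin{definition}[Hypergraphs and spectra]\label{defn:spectrum}
A hypergraph $\cH$ on a set $V$ is a family of subsets of $V$, called edges, each of size at least two.
\begin{itemize}
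\item It is $k$-uniform if all its edges have size $k$, and intersecting if any two of them meet.
\item An intersecting hypergraph is $3$-chromatic if for every $P\subseteq V$, some edge is included in $P$ or in $V\setminus P$.
\item For a family of sets $\cF$ and $E\in\cF$, let $I_\cF(E):=\{|E\cap F|\,\mid\,F\in\cF,\ F\neq E\}$. The intersection spectrum of $\cF$ is $I(\cF):=\bigcup_{E\in\cF}I_\cF(E)$.
\end{itemize}
\end{definition}

The word $3$-chromatic has its usual meaning here, because three colours always suffice for an intersecting hypergraph: use two colours on an inclusion-minimal edge, and the third one elsewhere.

\begin{definition}[Random sets]\label{defn:random}
A $p$-random subset of $O$ contains each element independently with probability $p$. Given a structure and $W\subseteq O$, let $\win_i(p,W)$ be the probability that player $i$ can enforce $Y\cap W$, where $Y$ is a $p$-random subset of $O$.
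\end{definition}

The remark below connects these definitions. Its second part holds since a $\frac12$-random set and its complement have the same distribution.

\begin{remark}\label{rmk:half}
A hypergraph $\cH$ on $V$ is intersecting and $3$-chromatic iff $\langle V,\cH,\cH\rangle$ is a determined structure. In every determined structure, $\win_1(\frac12,O)+\win_2(\frac12,O)=1$.
\end{remark}

\subsection{Main result and proof in the simplest case}\label{sect:main}

The main result is a bit stronger than a bound on the spectrum, since all the sizes are realised with one and the same edge.

\begin{theorem}[Intersection spectrum]\label{thm:main}
Let $k\geq 2$ and let $\cH$ be a $k$-uniform $3$-chromatic intersecting hypergraph. Then some edge $E$ satisfies
\[|I_\cH(E)|\ \geq\ \frac{k}{40\ln k}.\]
In particular $|I(\cH)|\geq k/(40\ln k)$.
\end{theorem}

Let us first deal with hypergraphs that have few vertices. Lemma~\ref{lem:poly} below is the standard polynomial argument of~\cite{Babai88,FW81,RW75}. It is proved here since the allowed sizes may depend on the set.

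\begin{lemma}\label{lem:poly}
Let $\cF$ be a family of subsets of a set $W$, none of which includes another. If $|W|\leq w$ and $|I_\cF(E)|\leq s$ for all $E\in\cF$, then $|\cF|\leq (w+1)^s$.
\end{lemma}

\begin{proof}
For $E\in\cF$ let us define a real function on $\{0,1\}^W$ by
\[P_E(x):=\prod_{\lambda\in I_\cF(E)}\Big(\sum_{v\in E}x_v-\lambda\Big).\]
It vanishes at the characteristic vector of every $F\in\cF\setminus\{E\}$. It does not vanish at that of $E$, since $|E\cap F|<|E|$ for all such $F$. So the $P_E$ are linearly independent. They all lie in the span of the multilinear monomials of degree at most $s$, whose number is at most $\sum_{i\leq s}\binom{w}{i}\leq(w+1)^s$.
\end{proof}

\begin{proposition}[Few vertices]\label{prop:few}
A $k$-uniform $3$-chromatic intersecting hypergraph $\cH$ on $n$ vertices has an edge $E$ such that $|I_\cH(E)|\geq(k-1)/\log_2(n+1)$.
\end{proposition}

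\begin{proof}
By Remark~\ref{rmk:half}, a $\frac12$-random set includes an edge with probability $\frac12$. It includes a given edge with probability $2^{-k}$, so $|\cH|\geq 2^{k-1}$. Lemma~\ref{lem:poly} concludes.
\end{proof}

Proposition~\ref{prop:few} gives the order $k/\log k$ when $n$ is polynomial in $k$, but only a constant for the example from Section~\ref{sect:example}. The next section removes the dependence on $n$.

\section{The concentration theorem}\label{sect:ct}

The proof of the concentration theorem has two ingredients: determinacy, which provides opposing strategies, and an inequality saying that a rare event stays rare after part of the randomness is disclosed. The first is phrased below through a lift of linear orders to the power set, the finite linear case of the lift from~\cite{LeRoux14}. Greater outcomes are thought of as better, and a set is penalised first for the worst outcome that it allows.

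\begin{definition}[Lift and best strategies]\label{defn:lift}
Let $<$ be a linear order on $O$. For $A,B\subseteq O$, let $A<^{\mathcal P}B$ if $A\neq B$ and the $<$-least element of $(A\setminus B)\cup(B\setminus A)$ belongs to $A$. If player $1$ can enforce $P$, let $\best_<(P)$ be the $<^{\mathcal P}$-greatest member of $\cE_1$ that is included in $P$.
\end{definition}

The relation $<^{\mathcal P}$ is a lexicographic order, hence linear, so $\best_<(P)$ is well defined. The construction of~\cite{LeRoux14} provides an opposing strategy for every outcome of the best set. Only the least outcome is needed here, and this case is also a form of the bottleneck theorem of Edmonds and Fulkerson~\cite{EF70}.

\begin{lemma}[Opposing strategy]\label{lem:oppose}
Let $\langle O,\cE_1,\cE_2\rangle$ be determined and let $<$ be a linear order on $O$. Assume that player $1$ can enforce $P$, and let $m$ be the least element of $\best_<(P)$. Then there is $G\in\cE_2$ such that $o\leq m$ for all $o\in G\cap P$.
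\end{lemma}

\begin{proof}
Let $M:=\best_<(P)$ and $Q:=\{o\in P\,\mid\,m<o\}$. For every $E\subseteq Q$, the least element of $(M\setminus E)\cup(E\setminus M)$ is $m$, so $M<^{\mathcal P}E$. By the choice of $M$, no such $E$ belongs to $\cE_1$, \textit{i.e.} player $1$ cannot enforce $Q$. By determinacy some $G\in\cE_2$ is disjoint from $Q$.
\end{proof}

The second ingredient is a well-known consequence of Bonami's hypercontractive inequality~\cite{Bonami70}, see~\cite{KKL88} or~\cite[Section 9.5]{ODonnell14}.

\begin{theorem}[Small-set expansion]\label{thm:sse}
Let $0\leq\rho\leq 1$ and let $X$ be a $\frac12$-random subset of $O$. Let $X'$ be obtained from $X$ as follows: independently for each $o\in O$, keep the membership of $o$ with probability $\rho$, and otherwise decide it by a new fair coin. Then for every family $\mathcal A$ of subsets of $O$,
\[\Pr[X\in\mathcal A\mbox{ and }X'\in\mathcal A]\ \leq\ \Pr[X\in\mathcal A]^{2/(1+\rho)}.\]
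\end{theorem}

It will be used in the following form.

\begin{lemma}[Partial disclosure]\label{lem:disclose}
Let $X$ be a $\frac12$-random subset of $O$, let $R$ be an independent $\rho$-random subset of $O$, and let $Z:=(R,X\cap R)$. For every family $\mathcal A$ of subsets of $O$,
\[\Ex\big[\Pr[X\in\mathcal A\mid Z]^2\big]\ \leq\ \Pr[X\in\mathcal A]^{2/(1+\rho)}.\]
\end{lemma}

\begin{proof}
Let $X'$ agree with $X$ on $R$ and be decided by new fair coins outside $R$. Given $Z$, the sets $X$ and $X'$ are independent and have the same distribution. So the left-hand side equals $\Pr[X\in\mathcal A\mbox{ and }X'\in\mathcal A]$, and the pair $(X,X')$ is distributed as in Theorem~\ref{thm:sse}.
\end{proof}

The proof of Theorem~\ref{thm:conc} uses the lift twice. The lift of an arbitrary order selects a strategy in a fair random set, which assigns a frequency to every outcome. (Any fixed selection rule would do for this first step.) The lift of the order by frequency then feeds Lemma~\ref{lem:oppose}. Note that the bound does not depend on the number of outcomes or of strategies.

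\begin{theorem}[Concentration]\label{thm:conc}
Let $\langle O,\cE_1,\cE_2\rangle$ be a determined structure of width at most $k$. There is a linear order $<$ on $O$ with the following property. Let $0<\rho<1$, let $w$ be a positive integer, and let $W$ consist of the $w$ greatest outcomes, or of all of them if $|O|\leq w$. Then
\[\win_1\Big(1-\frac{\rho}{2},\,W\Big)\ \geq\ \win_1\Big(\frac12,\,O\Big)\ -\ k\Big(\frac{k}{w}\Big)^{\frac{1-\rho}{2+2\rho}}.\]
\end{theorem}

\begin{proof}
Let us first define the order. Fix any linear order $<_0$ on $O$. For $P\subseteq O$, let $M(P):=\best_{<_0}(P)$ if player $1$ can enforce $P$, and $M(P):=\emptyset$ otherwise. Let $X$ be a $\frac12$-random subset of $O$, and for $o\in O$ let
\[\alpha_o:=\Pr[o\in M(X)].\]
Let $<$ be a linear order on $O$ such that $o<o'$ implies $\alpha_o\leq\alpha_{o'}$. Since $|M(X)|\leq k$, we have $\sum_o\alpha_o\leq k$. If $o\notin W$, there are $w$ outcomes whose frequency is at least $\alpha_o$, so $\alpha_o\leq k/w$. Therefore
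\begin{equation}\label{eq:tail}
\sum_{o\notin W}\alpha_o^{2/(1+\rho)}\ \leq\ \Big(\frac{k}{w}\Big)^{\frac{1-\rho}{1+\rho}}\sum_{o\notin W}\alpha_o\ \leq\ k\Big(\frac{k}{w}\Big)^{\frac{1-\rho}{1+\rho}}.
\end{equation}

Second, let us couple $X$ with a larger random set. Let $R$ be a $\rho$-random subset of $O$ that is independent of $X$, and let
\[Z:=(R,X\cap R),\qquad Y:=(X\cap R)\cup(O\setminus R),\qquad q_o(Z):=\Pr[o\in M(X)\mid Z].\]
The set $Y$ is $(1-\frac{\rho}{2})$-random, it includes $X$, and it is a function of $Z$. Let us call a value of $Z$ good if player $1$ can enforce $Y$ and $\best_<(Y)\subseteq W$. Then
\begin{equation}\label{eq:good}
\Pr[Z\mbox{ is good}]\ \leq\ \win_1\Big(1-\frac{\rho}{2},\,W\Big).
\end{equation}

Third, let us fix a value of $Z$ that is not good, and find $G\in\cE_2$ such that $G\cap Y\cap W=\emptyset$.
\begin{itemize}
\item If player $1$ cannot enforce $Y$, determinacy provides $G\in\cE_2$ that is disjoint from $Y$.
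\item Otherwise $\best_<(Y)$ is not included in $W$. Since $W$ is upward closed, the least element $m$ of $\best_<(Y)$ is not in $W$, and neither is any $o\leq m$. So the strategy $G$ from Lemma~\ref{lem:oppose}, applied to $Y$, is suitable.
\end{itemize}
This $G$ depends on the fixed value of $Z$ only. Whenever $M(X)$ is non-empty, it is a strategy of player $1$, so it meets $G$. Since $M(X)\subseteq X\subseteq Y$, it meets $G$ outside $W$. By the union bound, the Cauchy--Schwarz inequality, and $|G|\leq k$,
\begin{equation}\label{eq:bad}
\Pr[M(X)\neq\emptyset\mid Z]\ \leq\ \sum_{o\in G\setminus W}q_o(Z)\ \leq\ \Big(k\sum_{o\notin W}q_o(Z)^2\Big)^{1/2}.
\end{equation}

Finally, let us average over $Z$, bounding the conditional probability by $1$ for the good values and by~(\ref{eq:bad}) for the others. By concavity of the square root,
\[\win_1\Big(\frac12,\,O\Big)\ =\ \Pr[M(X)\neq\emptyset]\ \leq\ \Pr[Z\mbox{ is good}]+\Big(k\sum_{o\notin W}\Ex\big[q_o(Z)^2\big]\Big)^{1/2}.\]
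Lemma~\ref{lem:disclose}, applied to $\mathcal A:=\{P\subseteq O\,\mid\,o\in M(P)\}$, yields $\Ex[q_o(Z)^2]\leq\alpha_o^{2/(1+\rho)}$. The claim now follows from~(\ref{eq:tail}) and~(\ref{eq:good}).
\end{proof}

The next corollary is the form in which the theorem will be combined with linear algebra.

\begin{corollary}[Small core]\label{cor:core}
Let $\langle O,\cE_1,\cE_2\rangle$ be a determined structure all of whose strategies have size between $\ell$ and $k$. There are a player $i$ and a set $W$ of at most $256k^5$ outcomes such that $W$ includes at least $\frac14(\frac65)^\ell$ inclusion-minimal members of $\cE_i$.
\end{corollary}

\begin{proof}
By Remark~\ref{rmk:half} and up to swapping the players, $\win_1(\frac12,O)\geq\frac12$. Let us invoke Theorem~\ref{thm:conc} with $\rho:=\frac13$ and $w:=256k^5$. The error term is $k(k/w)^{1/4}=\frac14$, so $\win_1(\frac56,W)\geq\frac14$. A set that player $1$ can enforce includes an inclusion-minimal member of $\cE_1$, and a $\frac56$-random set includes a given member with probability at most $(\frac56)^\ell$. The union bound concludes.
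\end{proof}

\section{Applications of the concentration theorem}\label{sect:app}

Section~\ref{sect:app-spectrum} proves Theorem~\ref{thm:main} through a more general statement, Section~\ref{sect:app-div} gives a modular counterpart, and Section~\ref{sect:app-bool} rephrases the concentration theorem for monotone Boolean functions.

\subsection{The question of Erd\H{o}s and Lov\'asz}\label{sect:app-spectrum}

Neither uniformity nor the symmetry between the two players is essential for a large spectrum.

\begin{theorem}\label{thm:general}
Let $\langle O,\cE_1,\cE_2\rangle$ be a determined structure all of whose strategies have size between $\ell$ and $k$. There are a player $i$ and a strategy $E\in\cE_i$ such that
\[|I_{\cE_i}(E)|\ \geq\ \frac{\ell\ln(6/5)-\ln 4}{\ln(256k^5+1)}.\]
\end{theorem}

\begin{proof}
Let $i$ and $W$ be given by Corollary~\ref{cor:core}, and let $\cF$ consist of the inclusion-minimal members of $\cE_i$ that are included in $W$. Let $s$ be the maximum of $|I_\cF(E)|$ over $E\in\cF$. By Lemma~\ref{lem:poly},
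\[\frac14\Big(\frac65\Big)^\ell\ \leq\ |\cF|\ \leq\ (256k^5+1)^s.\]
It remains to take logarithms and to note that $I_\cF(E)\subseteq I_{\cE_i}(E)$.
\end{proof}

So a $3$-chromatic intersecting hypergraph has $\Omega(\ell/\log\ell)$ intersection sizes as soon as its edge sizes lie between $\ell$ and a fixed power of $\ell$. The uniform case only requires checking the constant.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $2\leq k\leq 200$ then $k\leq 40\ln k$, and the claim holds since $\cH$ has at least two edges. If $k>200$ then $k\ln(6/5)-\ln 4\geq 0.175\,k$ and $256k^5+1\leq k^7$, so
\begin{equation}\label{eq:const}
\frac{k\ln(6/5)-\ln 4}{\ln(256k^5+1)}\ \geq\ \frac{0.175\,k}{7\ln k}\ =\ \frac{k}{40\ln k}.
\end{equation}
By Remark~\ref{rmk:half}, Theorem~\ref{thm:general} applies to $\langle V,\cH,\cH\rangle$ with $\ell:=k$, which proves the claim.
\end{proof}

\subsection{Divisibility of intersection sizes}\label{sect:app-div}

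Once a small core is available, the modular method of~\cite{FW81} applies too. It shows that the spectrum meets some prescribed residue classes.

\begin{corollary}\label{cor:div}
Let $\cH$ be a $k$-uniform $3$-chromatic intersecting hypergraph. For every prime $p\leq k/(40\ln k)$ there are distinct edges $E$ and $F$ such that $|E\cap F|\equiv k\pmod p$.
\end{corollary}

\begin{proof}
Note that $k>200$ since $p\geq 2$. Let $W$ be given by Corollary~\ref{cor:core}, let $\cF$ be the set of the edges included in $W$, and assume that the claim fails. For $E\in\cF$ consider the polynomial $1-(\sum_{v\in E}x_v-k)^{p-1}$ over the field with $p$ elements. It equals $1$ at the characteristic vector of $E$, and $0$ at those of the other members of $\cF$. As in Lemma~\ref{lem:poly}, this yields $\frac14(\frac65)^k\leq|\cF|\leq(256k^5+1)^{p-1}$. By~(\ref{eq:const}) we get $p-1\geq k/(40\ln k)$, a contradiction.
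\end{proof}

\subsection{Monotone Boolean functions}\label{sect:app-bool}

Friedgut's theorem~\cite{Friedgut98} approximates a function with a DNF of width $k$ by a function of $2^{O(k)}$ variables. For monotone functions that also have a CNF of width $k$, the corollary below offers a different trade-off. The approximation is from below and involves polynomially many variables, at the cost of a small change of bias. Here $\Pr_p$ refers to independent bits that equal $1$ with probability $p$.

\begin{corollary}\label{cor:bool}
Let $f$ be a non-constant Boolean function that has a monotone DNF and a monotone CNF, both of width at most $k$. Let $0<\varepsilon<\frac12$ and $0<\delta<1$. There is a set $W$ of at most $\lceil k(k/\delta)^{2/\varepsilon}\rceil$ variables such that the function $g\leq f$, obtained by setting all the other variables to $0$, satisfies
\[\Pr\nolimits_{1/2+\varepsilon}[g=1]\ \geq\ \Pr\nolimits_{1/2}[f=1]-\delta.\]
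\end{corollary}

\begin{proof}
The terms of the DNF and the clauses of the CNF are the strategies of a determined structure of width at most $k$, where player $1$ can enforce exactly the sets on which $f$ equals $1$. Let us invoke Theorem~\ref{thm:conc} with $\rho:=1-2\varepsilon$ and $w:=\lceil k(k/\delta)^{2/\varepsilon}\rceil$. Since $\frac{1-\rho}{2+2\rho}\geq\frac{\varepsilon}{2}$ and $k/w\leq 1$, the error term is at most $k(k/w)^{\varepsilon/2}\leq\delta$.
\end{proof}

\section{Limitations}\label{sect:lim}

Section~\ref{sect:lim-spectrum} recalls classical examples showing that Theorem~\ref{thm:main} is nearly tight and that its assumptions matter. Section~\ref{sect:lim-core} examines the concentration theorem itself.

\subsection{Limitations on the spectrum}\label{sect:lim-spectrum}

The construction below is due to Erd\H{o}s and Lov\'asz~\cite{EL75}. It shows that Theorem~\ref{thm:main} cannot be improved by more than a factor of order $\log k$.

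\begin{proposition}\label{prop:fano}
For every $m\geq 1$ and $k=3^m$ there is a $k$-uniform $3$-chromatic intersecting hypergraph with at most $(k-1)/2$ intersection sizes.
\end{proposition}

\begin{proof}
Let $\cH_1$ be the Fano plane, which is not two-colourable. To build $\cH_{m+1}$, attach disjoint copies of $\cH_m$ to the seven points of the Fano plane. An edge is obtained by choosing a line, choosing one edge in the copy attached to each of its three points, and taking the union.

Given a two-colouring, each copy has a monochromatic edge by induction. Give its colour to the corresponding point; some line is then monochromatic, which yields a monochromatic edge of $\cH_{m+1}$. Moreover two lines share one or three points, so by induction any two edges, distinct or not, share an odd number of vertices. Therefore $\cH_m$ is intersecting and $I(\cH_m)\subseteq\{1,3,\dots,k-2\}$.
\end{proof}

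Determinacy cannot be weakened to the requirement that every set of fewer than $k$ vertices be avoided by some edge. Indeed, the lines of a projective plane of order $k-1$ meet this requirement, and their spectrum is $\{1\}$.

The lower bound $\ell$ in Theorem~\ref{thm:general} cannot be replaced with the size of the largest edge either. The edges $\{0,1\},\dots,\{0,n\}$ and $\{1,\dots,n\}$ form a $3$-chromatic intersecting hypergraph for all $n\geq 2$, and again the spectrum is $\{1\}$.

\subsection{Limitations on the core}\label{sect:lim-core}

Theorem~\ref{thm:conc} speaks about player $1$ only, but the strategies of player $2$ need to be small too.

\begin{proposition}\label{prop:one-sided}
For every $k\geq 1$ there is a determined structure satisfying the following:
\begin{itemize}
\item the strategies of player $1$ have size $k$,
\item $\win_1(\frac12,O)\geq\frac12$,
\item $\win_1(\frac56,W)\geq\frac14$ implies $|W|\geq\frac{k}{4}(\frac65)^k$.
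\end{itemize}
\end{proposition}

\begin{proof}
Let $\cE_1$ consist of $2^k$ disjoint sets of size $k$, and let $\cE_2$ consist of the sets that pick one outcome in each of them. This structure is determined, and $\win_1(\frac12,O)=1-(1-2^{-k})^{2^k}\geq 1-1/e$. A set $W$ includes at most $|W|/k$ members of $\cE_1$, so $\win_1(\frac56,W)\leq\frac{|W|}{k}(\frac56)^k$.
\end{proof}

The logarithm in Theorem~\ref{thm:main} comes from the ratio between the size of the core and $k$. Lemma~\ref{lem:poly} also holds with the bound $(ew/s)^s$ for $1\leq s\leq w$, so a core of size $O(k)$ would give a linear spectrum. Such a core cannot come from a mere sharpening of Theorem~\ref{thm:conc}, though.

\begin{proposition}\label{prop:grid}
For every $k\geq 2$ there is a determined structure of width $k$ such that $\win_1(\frac12,O)\geq\frac12$, and such that $\win_1(\frac56,W)\geq\frac14$ implies $|W|\geq k\log_6(k/2)$.
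\end{proposition}

\begin{proof}
Arrange $k^2$ outcomes in $k$ rows of equal length. The strategies of player $2$ are the rows, and those of player $1$ pick one outcome per row. This structure is determined, and $\win_1(\frac12,O)\geq 1-k2^{-k}\geq\frac12$. If $W$ has $w_j$ outcomes in row $j$, then
\[\win_1\Big(\frac56,W\Big)\ =\ \prod_j(1-6^{-w_j})\ \leq\ \exp\Big(-\sum_j 6^{-w_j}\Big)\ \leq\ \exp\big(-k\,6^{-|W|/k}\big),\]
where the last step is by convexity. If this is at least $\frac14$, then $k\,6^{-|W|/k}\leq\ln 4\leq 2$.
\end{proof}

Proposition~\ref{prop:grid} leaves room for a core of size $k(\log k)^{O(1)}$, which would give $\Omega(k/\log\log k)$ intersection sizes. I do not know whether such a core always exists.

\section{Conclusion}\label{sect:conc}

This article has shown that a $k$-uniform $3$-chromatic intersecting hypergraph has at least $k/(40\ln k)$ intersection sizes, where the previous bound had order $\sqrt{k}/\log k$. Together with Proposition~\ref{prop:fano}, this fixes the exponent in the question of Erd\H{o}s and Lov\'asz. The main step is a statement about arbitrary determined structures: a player who is granted a small advantage can do without all but polynomially many outcomes.

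The remaining logarithmic gap is open. By Proposition~\ref{prop:grid}, a proof of a linear bound along the present lines would have to find exponentially many edges on $O(k)$ vertices without requiring that a random set include one of them with constant probability.

\medskip

Finally, testing determinacy against a well-chosen random set also answers a question from Boolean complexity, this time exactly, and without the lift. Assume that a function of $n$ variables and its negation have DNFs with $N$ terms in total. Ehrenfeucht and Haussler~\cite{EH89} proved that the function has a decision tree with $2^{O(\log^2N\log n)}$ leaves. Jukna, Razborov, Savick\'y, and Wegener~\cite{JRSW99} gave examples that require $2^{\Omega(\log^2N)}$ leaves. Whether the factor $\log n$ can be dropped is posed as a problem in~\cite[Chapter 14]{Jukna12}, and I am not aware of an earlier answer. The proof below refines the frequent-variable argument of Fredman and Khachiyan~\cite{FK96} by choosing a suitable bias for each variable.

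\begin{proposition}\label{prop:tree}
If a Boolean function and its negation have DNFs with at most $N$ terms in total, where $N\geq 2$, then the function has a decision tree with at most $N^{4\ln N}$ leaves.
\end{proposition}

\begin{proof}
Let $\lambda:=\ln N$. Let us prove by induction on the number of variables that if the two DNFs have $a$ and $b$ terms with $a+b\leq N$, then $((a+1)(b+1))^{2\lambda}$ leaves suffice. This implies the claim since $(a+1)(b+1)\leq N^2$. Contradictory terms may be discarded, and a constant function needs one leaf, so let us assume that the function is not constant, whence $a,b\geq 1$.

For a literal $u$, let $a_u$ and $b_u$ be the numbers of terms of the two DNFs that contain the negation of $u$, and let $\gamma(u):=a_u/a+b_u/b$. Every term $T$ of one DNF contradicts every term of the other, so $\sum_{u\in T}\gamma(u)\geq 1$. Let us show that some variable $x$ satisfies
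\begin{equation}\label{eq:split}
e^{-\lambda\gamma(x)}+e^{-\lambda\gamma(\neg x)}\ \leq\ 1.
\end{equation}
Otherwise the variables can be drawn independently in such a way that every literal $u$ is true with probability less than $e^{-\lambda\gamma(u)}$. Then every term is true with probability less than $e^{-\lambda}=1/N$. So some input satisfies no term of either DNF, a contradiction.

Let us query such a variable $x$. In the branch where the literal $u\in\{x,\neg x\}$ is true, the DNFs keep $a-a_u$ and $b-b_u$ terms. Since $a+1\leq 2a$ and $b+1\leq 2b$,
\[\frac{(a-a_u+1)(b-b_u+1)}{(a+1)(b+1)}\ \leq\ \Big(1-\frac{a_u}{2a}\Big)\Big(1-\frac{b_u}{2b}\Big)\ \leq\ e^{-\gamma(u)/2}.\]
By the induction hypothesis, this branch needs at most $((a+1)(b+1))^{2\lambda}e^{-\lambda\gamma(u)}$ leaves. Adding up the two branches and invoking~(\ref{eq:split}) completes the induction.
\end{proof}

By the examples of~\cite{JRSW99}, this bound is optimal up to the constant in the exponent.

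\begin{thebibliography}{99}

\bibitem{Babai88}
L.~Babai. A short proof of the nonuniform Ray-Chaudhuri--Wilson inequality. \emph{Combinatorica}, 8:133--135, 1988.

\bibitem{Bonami70}
A.~Bonami. \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Annales de l'Institut Fourier}, 20:335--402, 1970.

\bibitem{BGS22}
M.~Buci\'c, S.~Glock, and B.~Sudakov. The intersection spectrum of 3-chromatic intersecting hypergraphs. \emph{Proceedings of the London Mathematical Society}, 124:680--690, 2022.

\bibitem{DF09}
I.~Dinur and E.~Friedgut. Intersecting families are essentially contained in juntas. \emph{Combinatorics, Probability and Computing}, 18:107--122, 2009.

\bibitem{EF70}
J.~Edmonds and D.~R. Fulkerson. Bottleneck extrema. \emph{Journal of Combinatorial Theory}, 8:299--306, 1970.

\bibitem{EH89}
A.~Ehrenfeucht and D.~Haussler. Learning decision trees from random examples. \emph{Information and Computation}, 82:231--246, 1989.

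\bibitem{EL75}
P.~Erd\H{o}s and L.~Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, pages 609--627. North-Holland, 1975.

\bibitem{FW81}
P.~Frankl and R.~M. Wilson. Intersection theorems with geometric consequences. \emph{Combinatorica}, 1:357--368, 1981.

\bibitem{FK96}
M.~L. Fredman and L.~Khachiyan. On the complexity of dualization of monotone disjunctive normal forms. \emph{Journal of Algorithms}, 21:618--628, 1996.

\bibitem{Friedgut98}
E.~Friedgut. Boolean functions with low average sensitivity depend on few coordinates. \emph{Combinatorica}, 18:27--35, 1998.

\bibitem{Gurvich75}
V.~Gurvich. Solution of positional games in pure strategies. \emph{USSR Computational Mathematics and Mathematical Physics}, 15(2):74--87, 1975.

\bibitem{GN21}
V.~Gurvich and M.~Naumova. Computing lexicographically safe Nash equilibria in finite two-person games with tight game forms given by oracles. arXiv:2108.05469.

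\bibitem{Jukna12}
S.~Jukna. \emph{Boolean Function Complexity: Advances and Frontiers}. Springer, 2012.

\bibitem{JRSW99}
S.~Jukna, A.~Razborov, P.~Savick\'y, and I.~Wegener. On P versus NP\,$\cap$\,co-NP for decision trees and read-once branching programs. \emph{Computational Complexity}, 8:357--370, 1999.

\bibitem{KKL88}
J.~Kahn, G.~Kalai, and N.~Linial. The influence of variables on Boolean functions. In \emph{Proceedings of FOCS}, pages 68--80, 1988.

\bibitem{LeRoux14}
S.~Le Roux. From winning strategy to Nash equilibrium. \emph{Mathematical Logic Quarterly}, 60:354--371, 2014.

\bibitem{LWZ20}
S.~Lovett, K.~Wu, and J.~Zhang. Decision list compression by mild random restrictions. In \emph{Proceedings of STOC}, 2020.

\bibitem{ODonnell14}
R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{RW75}
D.~K. Ray-Chaudhuri and R.~M. Wilson. On $t$-designs. \emph{Osaka Journal of Mathematics}, 12:737--744, 1975.

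\end{thebibliography}

\end{document}
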